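# Cusp Forms Modulo $p$ and the Quantum Hitchin System

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a curve of genus at least two over a finite field of characteristic $p>n$. We show that the quantum Hitchin system of $X$ has a global solution, a nonabelian theta function, for every oper whose $p$-curvature is everywhere regular nilpotent. Evaluating such solutions at rational points produces reductions modulo $p$ of cusp forms for $GL_n$, whose Hecke eigenvalues are read off from the Hasse divisors of the opers. Over the prime field, every cusp form with maximal Hasse divisor arises in this way, and the multiplicities on the two sides agree.

## 1. Introduction

In characteristic $p$, geometric Langlands duality diagonalizes a quantum integrable system. We show that eigenfunctions of this system are automorphic forms in the classical sense, reduced modulo $p$.

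### 1.1. Eigenfunctions of the Quantum Hitchin System

Bezrukavnikov and Braverman [BB] proved a Langlands duality for crystalline $\mathcal D$-modules over the locus of smooth spectral curves. Nevins [Ne] proved a mirabolic version, read it as a generic solution of the quantum Calogero–Moser system, and proposed to extract representation theory from such dualities. Later extensions treat integral spectral curves [Gr], other groups [CZ] and other tame levels [Sh]. An actual eigenfunction, however, is killed by the $p$-curvature. It therefore lives over the origin of the Hitchin base, which all of these results omit. We work over that point, in the unramified case.

Let $k=\overline{\mathbb F}_p$ with $p>n\ge2$. Let $X$ be a smooth projective connected curve of genus $g\ge2$, with canonical bundle $K$. Let $\mathcal B$ be the stack of $PGL_n$-bundles on $X$, let $\omega$ be its canonical bundle, and put $\mathcal L=\omega^{(1-p)/2}$. For $\Lambda\in\operatorname{Pic}X$, let $\mathcal B_\Lambda$ be the stack of rank $n$ bundles of determinant $\Lambda$, with scalar automorphisms removed. It is finite étale over a component of $\mathcal B$, and we write $Y_\Lambda$ for its stable locus.

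The quantum Hitchin Hamiltonians act on $\mathcal L$, and their joint eigenvalues are $SL_n$-opers on $X$. The opers $\sigma$ with nilpotent $p$-curvature $\Psi_\sigma$ form a finite scheme $\mathcal N$; let $m_\sigma$ be its length at $\sigma$. Following Mochizuki's usage for $n=2$, we call $\sigma\in\mathcal N$ *admissible* if $\Psi_\sigma^{n-1}$ vanishes nowhere. Let $\mathbb V_\sigma(\Lambda)$ be the generalized $\sigma$-eigenspace in $H^0(\mathcal B_\Lambda,\mathcal L)$.

**Theorem 1.1.** *On $Y_\Lambda$, the Hamiltonians split the Frobenius direct image $F_*\mathcal L$ as $\bigoplus_{\sigma\in\mathcal N}\mathcal V_\sigma$, where $\mathcal V_\sigma$ has rank $m_\sigma$. If $\sigma$ is admissible, then $\mathcal V_\sigma$ is a trivial bundle when $\deg\Lambda\equiv1\pmod n$, and $\dim\mathbb V_\sigma(\Lambda)=m_\sigma$ for every $\Lambda$.*

A general curve carries admissible opers of every rank: take symmetric powers of Mochizuki's indigenous bundles [Mo].

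### 1.2. Cusp Forms Modulo $p$

Now let $X$ be defined over $\mathbb F_q$, with $q=p^r$. Fix a line bundle $J$ of degree one over $\mathbb F_q$. An *automorphic form* will be a function on $\operatorname{Bun}_n(\mathbb F_q)$ invariant under tensoring with $J$. For a closed point $x$ put
$$T_{i,x}f(V)=\sum_{V\subset V'\subset V(x),\ \dim_{k(x)}V'/V=i}f(V').$$
Let $\mathcal C$ be the space of reductions to $k$ of $\overline{\mathbb Z}_p$-valued cusp forms.

Let $S$ be an effective divisor on $X_k$. A $k$-valued system of eigenvalues $(a_{i,x})$ *has Hasse divisor $S$* if:

1. $a_{1,x}=0$ exactly when $x$ lies under a point of $S$;
2. $\prod_xa_{1,x}^{\operatorname{ord}_x\varphi}=\varphi(S)$ for every $\varphi\in\mathbb F_q(X)^\times$ with divisor prime to $S$;
3. $a_{n-1,x}\neq0$ for almost all $x$.

Here $\varphi(S)$ is the product of the values of $\varphi$ on $S$, with multiplicities. So $S$ determines the $a_{1,x}$ up to an unramified twist. Let $\mathcal C_S\subset\mathcal C$ be the sum of the generalized eigenspaces with Hasse divisor $S$.

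Put $e=(n-1)(g-1)$. We call $S$ *maximal* if it has degree $e(q-1)$ and all its multiplicities are less than $q$.

An admissible oper has a Hasse divisor $S_\sigma$, the zero divisor of its essentially unique solution (Lemma 2.1). For a tuple $\boldsymbol\sigma=(\sigma_0,\dots,\sigma_{r-1})$ of admissible opers on the Frobenius twists $X^{(j)}$, set
$$S_{\boldsymbol\sigma}=\sum_j(F^j)^*S_{\sigma_j},\qquad \mathbb V_{\boldsymbol\sigma}(\Lambda)=\bigotimes_j\mathbb V_{\sigma_j}(\Lambda^{(j)}).$$
The divisor $S_{\boldsymbol\sigma}$ is maximal. A product $\prod_j(F^j)^*\psi_j$ is a section of $\mathcal L_q=\omega^{(1-q)/2}$. This bundle is a $(q-1)$st power, so a section $\psi$ has well-defined values $\operatorname{ev}\psi$ at rational points. Let $W_{\boldsymbol\sigma}$ be the space of $k$-valued automorphic forms whose restriction to the bundles of each determinant $\Lambda$ lies in $\operatorname{ev}\mathbb V_{\boldsymbol\sigma}(\Lambda)$.

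**Theorem 1.2.** *For every admissible $\boldsymbol\sigma$, the map $\operatorname{ev}$ is injective on $\mathbb V_{\boldsymbol\sigma}(\Lambda)$, and $W_{\boldsymbol\sigma}$ is a nonzero Hecke-stable subspace of $\mathcal C_{S_{\boldsymbol\sigma}}$. In particular, some unramified cuspidal eigenform for $GL_n$ has Hasse divisor $S_{\boldsymbol\sigma}$.*

**Theorem 1.3.** *Let $S$ be maximal. On each $\mathcal B_\Lambda$, every element of $\mathcal C_S$ is the evaluation of a section of $\mathcal L_q$. If $q=p$, then*
$$\mathcal C_S=\bigoplus_{\sigma\ \mathrm{admissible},\ S_\sigma=S}W_\sigma .$$
*In that case the number of unramified cuspidal representations with Hasse divisor $S$, up to unramified twist, equals the number of admissible opers with Hasse divisor $S$, counted with the multiplicities $m_\sigma$.*

When this number is one, the cusp form itself, reduced modulo $p$, is the restriction to rational points of a solution of the quantum Hitchin equations.

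### 1.3. Methods

Sections of $\omega^{1-p}$ can be integrated, by the Cartier operator, so sections of $\mathcal L$ behave like half-densities. We may therefore imitate the Hecke operators that Etingof, Frenkel and Kazhdan [EFK] study over local fields. At rational points the Cartier integral becomes a finite sum, and these operators become the $T_{i,x}$.

The main step is Proposition 3.1(3): a Hecke operator composed with its reverse is a matrix entry of $\Psi^{n-1}$. The Cartier operator is local, so this identity holds fiberwise on $F_*\mathcal L$. It provides a parallel transport on $\mathcal V_\sigma$ along Hecke modifications, which trivializes $\mathcal V_\sigma$. We do not use the Langlands correspondence over function fields.

Several ingredients come from earlier work. Bezrukavnikov and Travkin [BT] quantize the Hitchin system in characteristic $p$, discuss its spectrum on half-forms, and point out the analogy with the analytic Langlands correspondence. The first sentence of Theorem 1.1 is a version of their results. The differential equation in Proposition 3.1(2) is the analog of one in [BD, EFK], and our proof adapts the use of Cramer's rule in [CT]. Coefficient extraction as a substitute for integration is used in [SV]. For the four-punctured line, links between Hecke kernels and differential equations appear in [Ko, GMRS].

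For $n=2$, the liftings of ordinary indigenous bundles in [Mo], combined with [Ab], give a route to cuspidal *eigenvalues*. What is new here is the existence of global eigenfunctions, their identification with cusp forms in every rank, and the completeness statement.

Section 2 treats the Hamiltonians. Section 3 introduces the Hecke operators and proves Theorem 1.1. Section 4 passes to rational points, and Section 5 proves Theorems 1.2 and 1.3.

### 1.4. Future Directions

We do not describe forms whose Hasse divisor is not maximal, and we prove the equality of multiplicities only for $q=p$. We expect smaller Hasse divisors to correspond to vector-valued solutions. The computations behind Proposition 3.1 are local on $X$, so there should also be a mirabolic version for the Calogero–Moser system of [Ne]. Neither extension is proved here.

### 1.5. Notation and Conventions

We write $F$ for relative Frobenius, $\mathsf H=\bigoplus_{i=2}^nH^0(K^i)$ for the Hitchin base, and $d=(n^2-1)(g-1)=\dim Y_\Lambda$. Congruences of degrees are modulo $n$. We use the following standard facts [BNR, Fa, He].

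* **(F1)** If $\deg\Lambda\equiv1$, then $Y_\Lambda$ is a smooth Fano variety with a universal bundle, and its complement in $\mathcal B_\Lambda$ has codimension at least two.
* **(F2)** The Hitchin map $T^*Y_\Lambda\to\mathsf H$ is dominant. Its generic fiber and the generic spectral curve are geometrically integral.
* **(F3)** The sections of a positive power of $\omega^{-1}$ on $\mathcal B_\Lambda$ form a finite-dimensional space and vanish at unstable bundles.

## 2. Opers and Quantum Hamiltonians

In this section and the next, $X$ is a curve over $k$.

### 2.1. Nilpotent Opers

Put $N=K^{(n-1)(p-1)/2}$, a line bundle of degree $e(p-1)$. An *oper* is a differential operator $\sigma:N\to N\otimes K^n$ of the local form $\partial^n+s_2\partial^{n-2}+\dots+s_n$. This form is independent of the coordinate, because the exponent defining $N$ equals $(1-n)/2$ in $k$. Opers form an affine space $\operatorname{Op}$ over $\mathsf H$.

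Let $\mathcal E_\sigma$ be the bundle of $(n-1)$-jets of $N$, with the connection whose flat sections are jets of solutions. Its $p$-curvature is $\Psi_\sigma$. Locally the dual of $\mathcal E_\sigma$ is $\mathcal D/\mathcal D\sigma$, with $p$-curvature $\partial^p$. The characteristic polynomial of $\partial^p$ defines a map
$$\pi:\operatorname{Op}\to\mathsf H^{(1)}.$$
It is finite and flat of degree $p^d$, its leading term being Frobenius [JP; BT, Appendix]. By definition $\mathcal N=\pi^{-1}(0)$. Let $(R_\sigma,\mathfrak m_\sigma)$ be its local ring at $\sigma$.

Let $\beta_\sigma(x)$ be the coefficient of $\partial^{n-1}$ in the remainder of $\partial^{p(n-1)}$ modulo $\mathcal D\sigma$. We write $\beta(x)\in\mathcal O(\operatorname{Op})$ for the universal version.

**Lemma 2.1.** *Let $\sigma\in\mathcal N$.*

1. *We have $\beta_\sigma\ne0$ if and only if $\Psi_\sigma^{n-1}\ne0$. We then call $\sigma$ generically regular.*
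2. *In that case the solutions of $\sigma$ form a line subbundle $\mathcal S_\sigma\subset F_*N$ of degree $\ge0$, with equality exactly when $\sigma$ is admissible. Let $S_\sigma$ be the divisor of $F^*\mathcal S_\sigma\to N$. If $\sigma$ is admissible, then $S_\sigma$ has degree $e(p-1)$ and multiplicities less than $n$.*
3. *If $\sigma$ is admissible, then $\mathcal S_\sigma$ extends to a line bundle $\widetilde{\mathcal S}$ on $X^{(1)}\times\operatorname{Spec}R_\sigma$. For every quasicoherent $\mathcal M$ on this scheme, the kernel of the universal oper on $\mathcal M\otimes F_*N$ is $\mathcal M\otimes\widetilde{\mathcal S}$.*

*Proof.* (1) Suppose $\partial^{p(n-1)}$ is nonzero on $\mathcal D/\mathcal D\sigma$. It does not kill the generator $1$, and its image is a line stable under $\partial$. Such a line cannot be spanned by an operator of order less than $n-1$. The converse is clear.

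(2) By Cartier descent $F^*\mathcal S_\sigma=\ker\Psi$. The line bundles $G_j=\ker\Psi^{j+1}/\ker\Psi^j$ admit nonzero maps $G_j\to G_{j-1}\otimes K^p$. Since $\deg\mathcal E_\sigma=pn(n-1)(g-1)$, we get $\deg G_0\ge0$. Equality holds exactly when all these maps are isomorphisms, that is, when $\sigma$ is admissible. A local generator of $\ker\Psi$ is a nowhere vanishing $(n-1)$-jet, which bounds the multiplicities.

(3) Over $R_\sigma$, the operator $\Psi$ is cyclic with characteristic polynomial $T^n$, so it is locally one Jordan block. Its kernel is therefore a line subbundle whose formation commutes with tensor products. Flat sections are killed by $\Psi$, and we apply Cartier descent to this subbundle. ∎

### 2.2. The Hamiltonians

Let $G=PGL_n$ and $\mathfrak g_-=t^{-1}\mathfrak g[t^{-1}]$. Put $\tau=-d/dt$ and $\mathfrak a=\mathfrak g_-\rtimes k\tau$. In $U(\mathfrak a)$ consider the matrix $\mathsf a$ and its column determinant:
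$$\mathsf a_{ji}=\delta_{ji}\tau-E_{ij}t^{-1},\qquad \mathbf D=\sum_{w\in\mathfrak S_n}\operatorname{sgn}(w)\,\mathsf a_{w(1)1}\cdots \mathsf a_{w(n)n}=\tau^n+A_2\tau^{n-2}+\dots+A_n .$$

**Fact 2.2.** *The $A_i\in U(\mathfrak g_-)$ are $G[[t]]$-invariant vectors in the vacuum module of level $-n$. Under changes of coordinate they transform as the coefficients of an oper.*

Over $\mathbb C$, the invariance is [CM, Theorem 3.1], after applying $E\mapsto-E^{\mathsf T}$. The transformation law is the Feigin–Frenkel theorem [Fr, Chapters 4 and 8], since the Harish-Chandra image of $\mathbf D$ is the Miura product. Both assertions are identities in free $\mathbb Z[1/n!]$-modules, so they hold over $k$.

We recall the construction of [BD]. Take a family of bundles $V$, a point $x$, and a coordinate $z$ near $x$. Put $t=z-z(x)$ and trivialize $V$ on the formal disc. A lattice $L$ in the affine Grassmannian $\operatorname{Gr}$ gives a modification $V_L$, and the standard lattice $L_0$ gives $V$. Since $\omega=\det R\Gamma(\operatorname{ad}V)$, we have canonically
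$$\mathcal L(V_L)=\mathcal L(V)\otimes\theta(L),\qquad\theta(L)=\det(\operatorname{ad}L:\operatorname{ad}L_0)^{(1-p)/2}.$$
The level of $\theta$ is $n(p-1)=-n$.

View $\operatorname{Gr}$ as the space of bundles on $\mathbb P^1$ trivialized away from $0$. Then $\ker(G[t^{-1}]\to G)$, the formal translations of $t$, and the rotations of $t$ act on $\theta$, compatibly with relative determinants. So $U(\mathfrak a)$ acts on distributions, such as evaluation $\delta_L$ at $L$. For an invariant vector $A$ put
$$(P_A(x)\psi)(V)=\langle A\delta_{L_0},\psi\rangle .$$

The map $A\mapsto P_A(x)$ is a homomorphism to the crystalline differential operators on $\mathcal L$, and $\partial_xP_A=P_{[\tau,A]}$. These operators come from an action of the loop algebra at $x$. They therefore commute with the operators attached to any other point, and with modifications at any other point.

By Fact 2.2, $\partial^n+\sum P_{A_i}(x)\partial^{n-i}$ is an oper with commuting operator coefficients. This defines the action of $\mathcal O(\operatorname{Op})$ on $\mathcal L$.

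### 2.3. Three Identities

Let $u_1,\dots,u_n$ be central variables and put $\xi_j=\sum_i\mathsf a_{ji}u_i$. Let $\mathsf z$ be the matrix of central elements $(E_{ij}t^{-1})^p-(E_{ij}t^{-1})^{[p]}$, and put $\chi(T)=\det(T-\mathsf z)$. Let $B$ be the coefficient of $\tau^{n-1}$ in the remainder of $\tau^{p(n-1)}$ modulo $U(\mathfrak a)\mathbf D$. Thus $P_B(x)=\beta(x)$.

**Lemma 2.3.**

1. *The $\xi_j$ commute, and $u_1\mathbf D$ lies in the left ideal they generate.*
2. *$\chi(\tau^p)\in U(\mathfrak a)\mathbf D$.*
3. *Modulo $\tau^p$ and the entries of $\mathsf z$, the element $B$ is the coefficient of $(u_2\cdots u_n)^{p-1}$ in $\prod_{j\ge2}(\xi_j-u_j\xi_1)^{p-1}\big|_{u_1=1}$.*

*Proof.* (1) We have $\xi_j=u_j\tau-t^{-1}ue_j^{\mathsf T}$, and a direct computation gives $[\xi_j,\xi_l]=0$. Take Grassmann variables $\eta_j$ and put $\zeta_i=\sum_j\eta_j\mathsf a_{ji}$. The element $\sum u_i\zeta_i=\sum\eta_j\xi_j$ has square zero, so the $\zeta_i$ anticommute and have square zero. Multiplying this element on the left by $\zeta_2\cdots\zeta_n$ gives $\pm u_1\mathbf D\,\eta_1\cdots\eta_n$, which proves (1).

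For the other parts, let $h_m=\sum_{|\mathbf k|=m}[u^{\mathbf k}]\xi^{\mathbf k}$, where the brackets extract a coefficient. The MacMahon master theorem holds whenever the $\xi_j$ commute [GLZ]. It states that
$$\mathbf D(\tau+y)^{-1}=\sum_{m\ge0}(-1)^mh_m\,y^{-n-m}.\tag{2.1}$$

The matrix $A=ue_j^{\mathsf T}$ satisfies $A^2=u_jA$. Hence $\xi_j^{[p]}=-(A^p-u_j^{p-1}A)t^{-p}=0$. The map $\xi\mapsto\xi^p-\xi^{[p]}$ is $p$-linear, so
$$\xi_j^p=\sum_i\mathsf a'_{ji}u_i^p,\qquad \mathsf a'_{ji}=\delta_{ji}\tau^p-\mathsf z_{ij}.\tag{2.2}$$
The entries of $\mathsf a'$ are central.

(2) Write $\mathbf k=\mathbf k'+p\mathbf k''$ with $0\le k'_j<p$. By (2.2),
$$[u^{\mathbf k}]\xi^{\mathbf k}=[u^{\mathbf k'}]\xi^{\mathbf k'}\cdot[u^{\mathbf k''}](\mathsf a'u)^{\mathbf k''}.$$
Indeed, a monomial $u^{p\mathbf l}$ with $|\mathbf l|=|\mathbf k''|$ divides $u^{\mathbf k}$ only if $\mathbf l=\mathbf k''$. By the commutative master theorem, $\det(1-w^p\mathsf a')\sum h_mw^m$ is then a polynomial in $w$ of degree at most $n(p-1)$. By (2.1), $\chi((\tau+y)^p)\mathbf D(\tau+y)^{-1}$ is a polynomial in $y$. A nonzero remainder of $\chi(\tau^p)$ modulo $\mathbf D$ would contribute negative powers of $y$.

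(3) The coefficient of $y^{-1}$ in $(\tau+y)^{p(n-1)}\mathbf D(\tau+y)^{-1}$ is $B$. By (2.1), $B\equiv h_m$ modulo $\tau^p$, where $m=(n-1)(p-1)$. On the other hand,
$$(\xi_j-u_j\xi_1)^{p-1}=\sum_{l=0}^{p-1}\xi_j^l(u_j\xi_1)^{p-1-l}.$$
So the coefficient in the statement is the sum of those terms of $h_m$ with $k_2,\dots,k_n<p$. The other terms vanish by (2.2). ∎

### 2.4. The Azumaya Property and the Spectrum

On $Y=Y_\Lambda$, the crystalline differential operators on $\mathcal L$ form an Azumaya algebra of degree $p^d$ over $T^*Y^{(1)}$. Its restriction to the zero section is $\mathcal End(F_*\mathcal L)$ [BMR].

**Proposition 2.4.** *The algebra $\mathcal O(\operatorname{Op})$ acts on $\mathcal L$ through $\mathcal O(\mathcal N)$, and the generalized $\sigma$-eigenbundle $\mathcal V_\sigma\subset F_*\mathcal L$ has rank $m_\sigma$.*

*Proof.* The center is embedded by $\xi\mapsto\xi^p-\xi^{[p]}$. The symbols of the $E_{ij}t^{-1}$ are the entries of the Higgs field at $x$. So the coefficients of $\chi$ act as the classical Hitchin functions on $T^*Y^{(1)}$.

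These functions and the Hamiltonians generate a commutative domain. Over its fraction field, $\chi(\partial^p)$ kills $\mathcal D/\mathcal D\sigma$ for the universal oper $\sigma$, by Lemma 2.3(2). By (F2), $\chi$ is irreducible over the function field of $X^{(1)}$, after any extension of constants. It is separable since $n<p$, so it remains irreducible over the function field of $X$. It is therefore the characteristic polynomial of $\partial^p$. Thus $\pi^*\mathcal O(\mathsf H^{(1)})$ acts by the central Hitchin functions, which proves the first claim.

Let $E$ be the function field of $T^*Y^{(1)}$. By (F2), $\mathcal O(\operatorname{Op})\otimes_{\mathcal O(\mathsf H^{(1)})}E$ is a field of degree $p^d$ over $E$. It is thus a maximal subfield of the generic fiber of the Azumaya algebra. So the reduced characteristic polynomial of any $P\in\mathcal O(\operatorname{Op})$ equals its characteristic polynomial relative to $\pi$. Restricting to the zero section, we find that $P$ has the same characteristic polynomial on a fiber of $F_*\mathcal L$ as on $\mathcal O(\mathcal N)$. ∎

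## 3. Cartier–Hecke Operators

### 3.1. Hecke Correspondences and Twistings

Let $\mathcal H_i$ classify modifications $V\subset V'\subset V(x)$ of length $i$, up to twist. Let $\alpha:\mathcal H_i\to\mathcal B\times X$ remember $(V,x)$, and let $\gamma:\mathcal H_i\to\mathcal B$ remember $V'$.

The quotients of $\operatorname{ad}V$ and $\operatorname{ad}V'$ by their intersection are the relative tangent spaces of the two projections to $\mathcal B\times X$. The trace pairs them perfectly into $K_x^{-1}$. Taking determinants gives, as in [EFK, Theorem 1.1],
$$\gamma^*\omega\cong\alpha^*(\omega\boxtimes K^{-i(n-i)})\otimes\omega_\alpha^{2}.\tag{3.1}$$
For $i=1$ or $n-1$, this yields $\gamma^*\mathcal L\cong\alpha^*(\mathcal L\boxtimes N)\otimes\omega_\alpha^{1-p}$.

For any smooth map $\alpha$, the trace of relative Frobenius gives the *Cartier operator* $C:\omega_\alpha^{1-p}\to\mathcal O$. In relative coordinates $u_1,\dots,u_c$ it is
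$$f\,du^{1-p}\longmapsto(-1)^c\,\partial_1^{p-1}\cdots\partial_c^{p-1}f .$$
At the origin it extracts the coefficient of $\prod u_j^{p-1}$. It is linear over $p$-th powers and over functions on the base. Its values are killed by vertical derivations, and it is compatible with composition.

For a global section $\psi$, the section $C(\gamma^*\psi)$ is constant along the proper fibers of $\alpha$. Trivializing $K_x$, we obtain operators
$$H_i(x):H^0(\mathcal B_{\Lambda(ix)},\mathcal L)\to H^0(\mathcal B_\Lambda,\mathcal L).$$

We also need a local version. Write $\mathcal V=F_*\mathcal L$ on the stable locus of $\mathcal B$, which is a Deligne–Mumford stack. Consider chains $V_0\subset\dots\subset V_\ell$ of length one modifications at points $x_1,\dots,x_\ell$. They form a tower of projective bundles $\alpha$ over $\mathcal B\times X^\ell$, with a map $\gamma$ remembering $V_\ell$. On the Frobenius twist of the locus where $V_0$ and $V_\ell$ are stable, $C$ defines a map of vector bundles
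$$c:\gamma^*\mathcal V\longrightarrow\alpha^*\big(\mathcal V\boxtimes(F_*N)^{\boxtimes\ell}\big).$$
On the dense open set where every $V_j$ is stable, $c$ is the composite of the one-step maps. Where the $x_j$ are distinct, the modifications are independent and $c$ is $\mathfrak S_\ell$-equivariant. For the same reason, the operators $H_i(x)$ at distinct points commute.

### 3.2. Hecke Operators and Hamiltonians

For stable $V\subset V'$ of length one, let $\bar c:\mathcal V_{V'}\to\mathcal V_V$ be $c$ followed by evaluation at $x$. Let $\bar c^\dagger:\mathcal V_V\to\mathcal V_{V'}$ be the analogous map for $V'\subset V(x)$.

**Proposition 3.1.**

1. *The maps $c$ and $H_i(x)$ commute with $\mathcal O(\operatorname{Op})$.*
2. *In each variable $x_j$, the image of $c$ is killed by the universal oper $\partial^n+\sum P_{A_i}\partial^{n-i}$.*
3. *Up to a nonzero constant, $\bar c\,\bar c^\dagger=\beta(x)$ and $H_1(x)H_{n-1}(x)=\beta(x)$.*

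*Proof.* By density it suffices to treat a single step. Part (1) holds because $\mathcal O(\operatorname{Op})$ is generated by Hamiltonians at points other than $x$.

(2) Put $u=(1,u_2,\dots,u_n)^{\mathsf T}$ and $L_u=L_0+k\,t^{-1}u$. The $u_j$ are coordinates on the fiber of $\alpha$. The operator $\xi_j=u_j\tau-t^{-1}ue_j^{\mathsf T}$ maps $L_0$ into $L_u$ and kills $t^{-1}u$, so it stabilizes $L_u$. It acts on the line $\theta(L_u)$ by zero, because rotation of $t$ fixes $L_u$ and scales $\xi_j$. Hence $\xi_j\delta_{L_u}=0$, and Lemma 2.3(1) gives $\mathbf D\delta_{L_u}=0$.

Now $\langle A_i\tau^{n-i}\delta_{L_u},\psi\rangle$ is computed as follows. Move $V$ to $V_{gL_0}$ with $g\in\ker(G[t^{-1}]\to G)$, and modify it along $u$ at the point $x+\epsilon$. Evaluate $\psi$ there, and apply $A_i$ in $g$ and $\partial^{n-i}$ in $\epsilon$. Both motions respect (3.1). Extracting the coefficient of $\prod u_j^{p-1}$ therefore gives $P_{A_i}\partial^{n-i}C(\gamma^*\psi)$, and the claim follows.

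(3) Put $X_j=u_j\xi_1-\xi_j=t^{-1}u(e_j-u_je_1)^{\mathsf T}$ for $j\ge2$. All matrix products $X_jX_l$ vanish. The lattices $\prod_j(1+v_jX_j)L_0$ form an affine chart on the space of colength one sublattices of $L_u$.

Over the affine space with coordinates $(u,v)$, the bundle $\theta$ has one trivialization from the group action and another from (3.1). They differ by a unit of $k[u,v]$, which is a constant. So, up to a constant, the composite in question extracts the coefficient of $\prod u_j^{p-1}v_j^{p-1}$ from the pullback of $\psi$. It is thus given by the distribution
$$[(u_2\cdots u_n)^{p-1}]\prod_jX_j^{p-1}\,\delta_{L_0}.$$
The elements $\tau^p$ and $\mathsf z_{ij}$ act by zero on distributions. By Lemma 2.3(3) this distribution is $B\delta_{L_0}$, which defines the operator $\beta(x)$. ∎

### 3.3. Variation in a Linear System

Let $\deg\Lambda\equiv1$, and let $M$ be a line bundle of large degree $\ell\equiv0$. Let $X_M\subset X^\ell$ be the preimage of $|M|$. It is finite and flat over $|M|$, and generically an $\mathfrak S_\ell$-torsor, so it is reduced. For a line bundle $A$ on $X$, the restriction of $A^{\boxtimes\ell}$ to $X_M$ is the pullback of $\mathcal O_{|M|}(\deg A)$.

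For $s\in H^0(M)$, let $H_s$ be the product of the $H_1(x)$ over the zeros of $s$. By symmetry and normality of $|M|$, it is an operator-valued homogeneous polynomial in $s$ of degree $\deg N$. We write $s(S)$ for the product of the values of $s$ on a divisor $S$; this is a polynomial in $s$, defined up to a constant.

**Proposition 3.2.** *Let $\sigma$ be generically regular. Modulo $\mathfrak m_\sigma$, the map $H_s:\mathbb V_\sigma(\Lambda\otimes M)\to\mathbb V_\sigma(\Lambda)$ equals $s(S_\sigma)\,G(s)$. Here $G$ is homogeneous of degree $\deg\mathcal S_\sigma$ in the $p$-th powers of the coordinates of $s$.*

*Proof.* For a global section $\psi$, the section $c(\psi)$ is constant along the fibers of $\alpha$. It is therefore a symmetric section of $\mathbb V_\sigma(\Lambda)\otimes(F_*N)^{\boxtimes\ell}$ over $X_M^{(1)}$. By Proposition 3.1(2), its reduction modulo $\mathfrak m_\sigma$ takes values in the subbundle $\mathcal S_\sigma^{\boxtimes\ell}$ generically, and hence everywhere. It descends to a vector-valued section of $\mathcal O(\deg\mathcal S_\sigma)$ on $|M|^{(1)}$. Evaluating at the $x_j$ pulls this section back by Frobenius and multiplies it by $s(S_\sigma)$. ∎

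### 3.4. Proof of Theorem 1.1

The first assertion is Proposition 2.4. Let $\sigma$ be admissible, and keep $\Lambda$ and $M$ as above.

Let $Z$ be the space of chains with $V_0\in Y_\Lambda$, $(x_j)\in X_M$ and $V_\ell\in Y_{\Lambda\otimes M}$. We omit Frobenius twists from the notation. By Proposition 3.1 and Lemma 2.1(3), $c$ restricts on $Z$ to a map
$$\gamma^*\mathcal V_\sigma\longrightarrow\alpha^*\big(\mathcal V_\sigma\boxtimes_{R_\sigma}\widetilde{\mathcal S}^{\boxtimes\ell}\big).$$
The bundle $\widetilde{\mathcal S}^{\boxtimes\ell}$ is pulled back from a line bundle of degree zero on $|M|\times\operatorname{Spec}R_\sigma$, which is trivial. So $c$ becomes a symmetric family of maps $(\mathcal V_\sigma)_{V_\ell}\to(\mathcal V_\sigma)_{V_0}$.

We claim that this map depends only on $V_0$ and $V_\ell$. Let $\mathbf P$ be the projective bundle over $Y_\Lambda\times Y_{\Lambda\otimes M}$ with fibers $\mathbb P\operatorname{Hom}(V_0,V_\ell)$. Let $\mathbf P^\circ$ be the locus of injective maps. For large $\ell$, a homomorphism can be prescribed arbitrarily at two points of $X$. A noninjective one is singular at both, so the complement of $\mathbf P^\circ$ has codimension at least two.

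The map $Z\to\mathbf P^\circ$ is proper, surjective, and generically an $\mathfrak S_\ell$-torsor. By normality, $c$ descends to $\mathbf P^\circ$ and extends to $\mathbf P$. It is then constant on the projective fibers. We obtain a map $\Phi:\mathrm{pr}_2^*\mathcal V_\sigma\to\mathrm{pr}_1^*\mathcal V_\sigma$ on $Y_\Lambda\times Y_{\Lambda\otimes M}$.

Choose a divisor in $|M|$ avoiding the zeros of $\beta_\sigma$. A general chain over it consists of stable bundles. By Proposition 3.1(3), every $\bar c$ along this chain is invertible on $\mathcal V_\sigma$. So $\Phi$ is invertible at some point $(y_1,y_2)$.

Identify $Y_{\Lambda\otimes M}$ with $Y_\Lambda$ by an $n$th root of $M$. Restricting $\Phi$ to the two slices through $(y_1,y_2)$ gives generically invertible maps
$$\mathcal O^{m_\sigma}\to\mathcal V_\sigma\to\mathcal O^{m_\sigma}.$$
Their composite is a constant invertible matrix, because $Y_\Lambda$ is projective. Hence $\mathcal V_\sigma$ is trivial, and $\dim\mathbb V_\sigma(\Lambda)=m_\sigma$ by (F1).

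Finally, let $\Lambda$ be arbitrary and suppose $\beta_\sigma(x)\neq0$. By Proposition 3.1(3), $H_1(x):\mathbb V_\sigma(\Lambda(x))\to\mathbb V_\sigma(\Lambda)$ is surjective. The sequence $\dim\mathbb V_\sigma(\Lambda(jx))$ is thus nondecreasing in $j$. It is also periodic, so it is constant and equals $m_\sigma$. ∎

## 4. Values at Rational Points

From now on $X$ is defined over $\mathbb F_q$.

### 4.1. Evaluation

There is a line bundle $\kappa$ over $\mathbb F_q$ with $\kappa^2\cong K$ [We, XIII.12]. Put
$$\lambda(V)=\det R\Gamma(V\otimes\kappa),\qquad\Theta(V)=\lambda(V)^{-n}\otimes\lambda(\det V).$$
Up to a constant line, Deligne's formula [De1] gives
$$\det R\Gamma(V\otimes W)\cong\det R\Gamma(V)^{\operatorname{rk}W}\otimes\det R\Gamma(W)^{\operatorname{rk}V}\otimes\langle\det V,\det W\rangle.$$
Together with Serre duality, it yields the following isomorphisms over $\mathbb F_q$.

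* On each component of $\operatorname{Bun}_n$, we have $\Theta^{-2}\cong\omega$, and $\Theta(V\otimes M)\cong\Theta(V)$ for a fixed line bundle $M$.
* When $V'$ and $\det V$ are fixed, $\det R\Gamma(V^*\otimes V')^{-1}\cong\Theta(V)$.

We fix the isomorphisms $\Theta^{-2}\cong\omega$. Then $\mathcal L_q=\Theta^{q-1}$ is trivialized at a rational point by the $(q-1)$st power of any nonzero rational vector. This defines $\operatorname{ev}$. Tensoring with a rational line bundle changes it only by a sign in each degree.

Let $C_q$ be the trace map for $F^r$. We use the following case of the coherent fixed point formula [De2]. Let $Y$ be smooth, projective and geometrically connected over $\mathbb F_q$, with $H^{>0}(Y,\mathcal O)=0$. Then
$$\sum_{y\in Y(\mathbb F_q)}\phi(y)=(-1)^{\dim Y}C_q(\phi)\qquad\text{for }\phi\in H^0(Y_k,\omega_Y^{1-q}).\tag{4.1}$$

Using $C_q$ in Section 3.1 gives operators $H_i^{[q]}(y)$ on sections of $\mathcal L_q$. Since $C_q$ is an iterated Cartier operator, they act on products $\prod(F^j)^*\psi_j$ by $\bigotimes_jH_i(y^{(j)})$.

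For an effective divisor $D=\sum n_xx$ put $T_D=\prod T_{1,x}^{n_x}$, and put $T_s=T_{\operatorname{div}s}$.

**Lemma 4.1.** *We have $T_{i,x}\circ\operatorname{ev}=\pm\operatorname{ev}\circ\prod_{y|x}H^{[q]}_i(y)$. The resulting sign for $T_D$ depends only on the degrees of $D$ and of the bundles.*

*Proof.* Computing $\lambda(V')/\lambda(V)$ and $\lambda(\det V')/\lambda(\det V)$ gives
$$\gamma^*\Theta\cong\alpha^*(\Theta\boxtimes\kappa^{i(n-i)})\otimes\omega_\alpha^{-1}.$$
Its inverse square agrees with (3.1) up to a constant in each degree, because global functions on $\operatorname{Bun}_n$ are locally constant. The constant lies in $\mathbb F_q^\times$, so it contributes a sign on $\mathcal L_q$.

Compose these isomorphisms over the points $y$ above $x$. A permutation of the points introduces $\operatorname{sgn}^{i(n-1)}$ on the left and $\operatorname{sgn}^{i(n-i)}$ on the right. These signs agree, so the composite is defined over $\mathbb F_q$. The factor $\bigotimes_y\kappa_y^{i(n-i)(q-1)}$ is trivialized as a $(q-1)$st power. Now apply (4.1) to the Weil restriction of the Grassmannian of $V_x$, which has dimension $i(n-i)\deg x$. ∎

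### 4.2. Nonvanishing and Eigenvalues

The definition of $W_{\boldsymbol\sigma}$ makes sense for any tuple of nilpotent opers. By Lemma 4.1, Proposition 3.1(1) and (F3), it is a finite-dimensional Hecke-stable space of functions supported on semistable bundles. Proposition 3.1(3) gives the following dichotomy.

**(4.2)** *If every $\sigma_j$ is generically regular, then $T_{1,x}T_{n-1,x}$ is invertible on $W_{\boldsymbol\sigma}$ for almost all $x$. Otherwise it is nilpotent for all $x$.*

We also use a simple observation, proved by writing $f=T_Df'$ with $D$ of suitable degree.

**(4.3)** *Suppose almost all $T_{1,x}$ act invertibly on a space of forms. If every element of the space vanishes in degrees $\equiv1$, then the space is zero.*

**Proposition 4.2.** *The map $\operatorname{ev}$ is injective on $\bigoplus_{\boldsymbol\sigma\ \mathrm{admissible}}\mathbb V_{\boldsymbol\sigma}(\Lambda)$. For admissible $\boldsymbol\sigma$, every system of eigenvalues in $W_{\boldsymbol\sigma}$ has Hasse divisor $S_{\boldsymbol\sigma}$.*

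*Proof.* Almost all $H_1(y)$ are invertible on these spaces, so we may assume $\deg\Lambda\equiv1$. Apply Theorem 1.1 and the projection formula $r$ times. They show that $\bigoplus\mathbb V_{\boldsymbol\sigma}(\Lambda)\otimes\mathcal O$ is a direct summand of $F^r_*\mathcal L_q$ on $Y_\Lambda$.

So for any nonzero $\psi$ in this sum, some $\mathcal O$-linear functional on $F^r_*\mathcal L_q$ sends $\psi$ to $1$. By duality for $F^r$, there is $\psi^\vee\in H^0(\mathcal L_q)$ with $C_q(\psi\psi^\vee)=1$. In particular the Fano variety $Y_\Lambda$ is Frobenius split, so $H^{>0}(Y_\Lambda,\mathcal O)=0$ [BK, §1.2]. Now (4.1) gives $\sum_y\psi(y)\psi^\vee(y)=\pm1$. Hence $\operatorname{ev}\psi\ne0$.

Put $S=S_{\boldsymbol\sigma}$, and let $s,s'$ be nonzero rational sections of a line bundle $M$ of large degree $\equiv0$. In Proposition 3.2, $G$ is constant for each $\sigma_j$. So, in degrees $\equiv1$, the operator $s'(S)T_s-s(S)T_{s'}$ is induced by a map into $(\sum_j\mathfrak m_{\sigma_j})\mathbb V_{\boldsymbol\sigma}$. It is therefore nilpotent in these degrees.

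Let $a(s)$ be the eigenvalue of $T_s$ on an eigenform in $W_{\boldsymbol\sigma}$. By (4.2) and (4.3), $s'(S)a(s)=s(S)a(s')$. Choosing $s'$ to avoid a finite set of points, we get
$$a(s)=\mathrm{const}\cdot s(S),\qquad\mathrm{const}\neq0.\tag{4.4}$$
Any effective divisor can be enlarged to have large degree $\equiv0$ by adding points prime to $S$. So (4.4) gives conditions 1 and 2 of Section 1.2, and (4.2) gives condition 3. ∎

Conversely, any system with Hasse divisor $S$ satisfies (4.4) for all $M$ of large degree.

## 5. Cuspidality and Completeness

### 5.1. Automorphisms of Order $p$

Call a bundle over $\mathbb F_q$ *good* if the order of its automorphism group is prime to $p$. Call a set of bundles *bounded* if the differences of their Harder–Narasimhan slopes are bounded. Cusp forms are supported on a fixed bounded set.

**Lemma 5.1.** *Let $W$ be a space of $k$-valued functions on $\operatorname{Bun}_m(\mathbb F_q)$ supported on a bounded set. Suppose almost all $T_{1,x}$ act invertibly on $W$. Then $W$ is supported on good bundles.*

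*Proof.* Let $\epsilon$ be an automorphism of $V$ of order $p$, and put $V_1=\ker(\epsilon-1)$. Let $D$ be a reduced divisor avoiding a suitable finite set. In the sum $T_Df(V)$, only modifications $V'$ fixed by $\epsilon$ contribute modulo $p$. These are taken along lines in $V_1$, so $V/V_1$ is a quotient of $V'$. For large $\deg D$, such a $V'$ lies outside the bounded set. Thus every element of $T_DW=W$ vanishes at $V$. ∎

### 5.2. A Degree Bound

Let $M$ be a line bundle of large degree and put $\nu=h^0(M)$. Let $Q$ be a homogeneous polynomial on $H^0(M)\otimes k$ of degree $j(q-1)>0$. Put $T_Q=\sum_{s\neq0}Q(s)T_s$, the sum being over rational sections.

**Lemma 5.2.** *Let $f$ be a $k$-valued function supported on good bundles of rank $m$.*

1. *If $j<\nu-(m-1)(g-1)$, then $T_Qf=0$.*
2. *Let $m=n$ and $j=\nu-e$. Suppose $f$ and $T_Qf$ are supported on a bounded set, and $\deg M$ is large in terms of that set. Then, for $\deg\Lambda\equiv1$, the restriction of $T_Qf$ to determinant $\Lambda$ is the evaluation of a section of $\mathcal L_q$.*

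*Proof.* Modulo $p$, $T_Df(V)$ is the sum of $f(V')$ over all $V'\supset V$ whose determinant divisor is $D$. Indeed, the number of chains from $V$ to a given $V'$ is $1$ modulo $q$, since each step is the choice of a point of a projective space. Therefore
$$T_Qf(V)=-\sum_{V'}\frac{f(V')}{|\operatorname{Aut}V'|}\sum_{\phi\in\operatorname{Hom}(V,V')}Q(\det\phi).$$
Here $V'$ runs over the good bundles of determinant $\det V\otimes M$.

The polynomial $Q(\det\phi)$ has degree $mj(q-1)$. By Riemann–Roch, $\dim\operatorname{Hom}(V,V')\ge m\big(\nu-(m-1)(g-1)\big)$. A polynomial of degree less than $b(q-1)$ sums to zero over $\mathbb F_q^b$. This proves (1).

For (2), put $b=n(\nu-e)$. Let $U\subset\mathcal B_\Lambda$ be the open set where $H^1(V^*\otimes V')=0$ for all $V'$ that contribute. For large $\deg M$, it contains $Y_\Lambda$ and the bundles of determinant $\Lambda$ in the given bounded set. Rigidify the determinant of $V$. Over $U$, the spaces $\operatorname{Hom}(V,V')$ then form a bundle $\mathcal G$ of rank $b$, with $(\det\mathcal G)^{-1}\cong\Theta$.

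A polynomial of degree $b(q-1)$ sums to $(-1)^b$ times its coefficient of $\prod\phi_i^{q-1}$. This coefficient is its image in
$$\operatorname{Sym}^{b(q-1)}\mathcal G^*/(q\text{-th powers})\cong(\det\mathcal G)^{1-q}\cong\mathcal L_q .$$
So on $U$, the function $T_Qf$ is the evaluation of a section, which extends to $\mathcal B_\Lambda$ by (F1). Outside $U$ the function vanishes by hypothesis, and the section vanishes by (F3). ∎

Now let $S$ be maximal. For large $\deg M$, choose coordinates on $H^0(M)\otimes k$ that include the values at the points of $S$ and of the finitely many divisors $S_\sigma$. Then $s(S)$ is a monomial with exponents less than $q$. Let $Q$ be the complementary monomial, so that $Q(s)\,s(S)$ is the product of the $(q-1)$st powers of all the coordinates. Its degree is $(\nu-e)(q-1)$.

The ideal of $q$-th powers does not depend on the coordinates. So for every homogeneous $\Phi$ of degree $e(q-1)$,
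$$\sum_sQ(s)\Phi(s)=\mathrm{const}\cdot\big(\text{coefficient of }s(S)\text{ in }\Phi\big),\qquad\mathrm{const}\ne0.\tag{5.1}$$
By (4.4), $T_Q$ has a nonzero eigenvalue on every system with Hasse divisor $S$. We use this $Q$ in the rest of the paper.

### 5.3. Proof of Theorem 1.2

By Theorem 1.1 and Proposition 4.2, it remains to show that $W_{\boldsymbol\sigma}\subset\mathcal C$.

Let $\mathsf A$ be the $\mathbb Z_p$-module of finitely supported automorphic forms spanned by the elements $[V]=|\operatorname{Aut}V|\,\delta_V$. We have $T_{i,x}[V']=\sum[V]$, summed over the modifications $V\subset V'$ of type $(i,x)$. By (4.2) and Lemma 5.1, $W_{\boldsymbol\sigma}$ lies in the image of $\mathsf A\otimes k$.

*Step 1: $\mathsf A$ is finitely generated over the Hecke operators at one point $x$.* Suppose the Harder–Narasimhan polygon of $V$ has a slope gap greater than $2g-2+\deg x$ at rank $m$. Then $V=V_1\oplus V_2$, where $V_1$ has rank $m$ and the larger slopes.

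The terms $V''$ of $T_{n-m,x}[V_1\oplus V_2(x)]$ contain $V_1(-x)\oplus V_2$ with colength $m$. A rank $j$ subsheaf of $V''$ meets this bundle in colength at most $\min(j,m)$. So the polygon of $V''$ lies on or below that of $V$. Equality forces $V_1\subset V''$, that is, $V''=V$. By induction on polygons, the finitely many classes with small gaps generate $\mathsf A$.

It follows that the full Hecke algebra $\mathbb T\subset\operatorname{End}\mathsf A$ is flat and of finite type over $\mathbb Z_p$. Let $a:\mathbb T\to k$ be a system occurring in $W_{\boldsymbol\sigma}$, with kernel $\mathfrak m$.

*Step 2: every lift $\tilde a:\mathbb T\to\overline{\mathbb Z}_p$ of $a$ is cuspidal.* Since $\mathsf A$ is finite and faithful over $\mathbb T$, some nonzero $\overline{\mathbb Q}_p$-valued functional on $\mathsf A$ has eigenvalues $\tilde a$. Composing it with $V\mapsto[V^*]$ gives an automorphic eigenform. Put $q_x=q^{\deg x}$ and consider its Hecke polynomials
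$$\sum_i(-1)^iq_x^{i(i-1)/2}\,\tilde a_{i,x}\,T^{n-i}.$$
By Langlands' theorem [Ln], there are cuspidal eigenforms $f_b$ on $GL_{n_b}$, with $\sum n_b=n$, and constants $z_b$ with the following property. The roots of these polynomials are $z_b^{\deg x}$ times the roots of the Hecke polynomials of the $f_b$. We take the $f_b$ to be $J$-invariant. Their eigenvalues are then integral, and their central characters have finite order.

Since $\tilde a$ is integral, any $i$ roots have total valuation at least $\binom i2v(q_x)$. Applying this to one block gives $v(z_b)\ge0$. Applying it to two blocks shows that at most one $z_b$ is a unit. As $a_{1,x}\ne0$ for almost all $x$, exactly one is a unit, and $a_{1,x}\equiv z_b^{\deg x}a_{1,x}(f_b)$.

Lemma 5.1 now applies to a nonzero reduction of $f_b$. If $n_b<n$, then Lemma 5.2(1) shows that $a(T_Q)=0$, contrary to the choice of $Q$. Hence $n_b=n$.

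*Step 3: conclusion.* By flatness, the lifts of $a$ are dense in every component of $\operatorname{Spec}\mathbb T$ through $\mathfrak m$. By Step 2 there are finitely many of them. These components are therefore finite over $\mathbb Z_p$, with $\mathfrak m$ as their only closed point. So they form a connected component of $\operatorname{Spec}\mathbb T$.

The corresponding summand $\mathsf A_{\mathfrak m}$ of $\mathsf A$ has finite rank. A finitely supported form that generates a finite-dimensional Hecke module is cuspidal [La, §8]. So $\mathsf A_{\mathfrak m}$ consists of cusp forms. The $\mathfrak m$-part of $W_{\boldsymbol\sigma}$ lies in the image of $\mathsf A_{\mathfrak m}\otimes k$, and hence in $\mathcal C$. ∎

### 5.4. Proof of Theorem 1.3

Almost all $T_{1,x}$ are invertible on $\mathcal C_S$, and so is $T_Q$. By Lemma 5.1, $\mathcal C_S$ is supported on good bundles. Write $f\in\mathcal C_S$ as $T_Qf'$ with $f'\in\mathcal C_S$. Lemma 5.2(2) shows that $f$ is the evaluation of a section in degrees $\equiv1$. Writing $f=T_Df''$ and using Lemma 4.1 gives the same conclusion in every degree. This proves the first assertion.

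Now let $q=p$. By Proposition 2.4, $\mathcal C_S\subset\sum_{\sigma\in\mathcal N}W_\sigma$. Hence $\mathcal C_S$ lies in the sum of the parts $W_{\sigma,S}\subset W_\sigma$ with Hasse divisor $S$.

Suppose $W_{\sigma,S}\ne0$. By (4.2), $\sigma$ is generically regular. Take $\deg M\equiv0$. In degrees $\equiv1$, the operator $T_Q$ is induced by $\sum_sQ(s)H_s$, up to a constant. By Proposition 3.2 and (5.1), its reduction modulo $\mathfrak m_\sigma$ is a multiple of the coefficient of $s(S)$ in $s(S_\sigma)G(s)$.

If $\deg\mathcal S_\sigma>0$, this coefficient vanishes, because $s(S)$ has exponents less than $p$. It also vanishes if $\deg\mathcal S_\sigma=0$ and $S_\sigma\neq S$. In either case $T_Q$ is nilpotent on $W_\sigma$ in degrees $\equiv1$. But $T_Q$ is invertible on $W_{\sigma,S}$, so (4.3) gives $W_{\sigma,S}=0$, a contradiction.

Thus $\sigma$ is admissible and $S_\sigma=S$. Theorem 1.2 gives the opposite inclusion, and Proposition 4.2 shows that the sum is direct.

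Finally, put $\Gamma=\operatorname{Pic}(X)(\mathbb F_q)/J^{n\mathbb Z}$. We have shown that $\dim\mathcal C_S=|\Gamma|\sum m_\sigma$. By multiplicity one, this is the number of $J$-invariant unramified cuspidal representations with Hasse divisor $S$. The characters of $\Gamma$ act freely on these representations, because almost all $a_{1,x}$ are nonzero. The orbits are the classes modulo unramified twist, so there are $\sum m_\sigma$ such classes. ∎
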